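\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\mcal}{\mathcal}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\renewcommand{\P}{\mathbf P}
\newcommand{\tube}[1]{{]}#1{[}}

\title{Uniformization of $p$-adic hyperbolic curves modulo the maximal ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

All hyperbolic Riemann surfaces have the same universal cover. This article asks how much of this remains true over $\overline{\Q}_p$. We will show that the stable reductions of the finite étale covers of a hyperbolic curve form a projective system which, up to isomorphism, does not depend on the curve.

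Resolution of non-singularities says that this projective system is large: every model of a hyperbolic curve $X$ is dominated by the stable model of a finite étale cover. After a first result of A. Tamagawa \cite{tamagawa}, it was proved by E. Lepage for Mumford curves \cite{lepage}, and by S. Mochizuki and S. Tsujimura for all hyperbolic curves over $\overline{\Q}_p$ \cite[th. A]{MT}. It does not say what the projective system is.

The same question appears in the theory of perfectoid spaces. B. Heuer conjectured, as did D. Hansen, that the universal pro-finite-étale cover of a proper curve is locally constant in moduli, and Heuer asked if it could be the same for all curves of genus at least $2$ over $\C_p$ (\cite[\S1.2, \S6]{heuer}). By analogy with the Ehrenpreis conjecture \cite{KM}, D. Litt asked if any two such curves have finite étale covers whose stable models are isomorphic modulo $p^n$ (\cite[question 6.3]{heuer}).

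Let $Y$ run over the pointed connected finite étale covers of $X$. Let $\overline Y$ be the smooth compactification of $Y$ and let $Y_s$ be its stable reduction. We set
\[\widetilde X_s=\text{``}\varprojlim_Y\text{''}\,Y_s,\qquad |\widetilde X|=\varprojlim_Y\overline Y{}^{\,\mathrm{an}}.\]
The first is a pro-scheme over $\overline{\F}_p$. The second is a compact space, whose quotient by the fundamental group of $X$ is the Berkovich space of $\overline X$. Our main result answers the uniformization question for these two objects.

\begin{thm}[{th. \ref{unif}}]
Let $X$ and $X'$ be hyperbolic curves over $\overline{\Q}_p$. There is an isomorphism $\widetilde X_s\simeq\widetilde X'_s$, and it induces a homeomorphism $|\widetilde X|\simeq|\widetilde X'|$. One can choose it so that it sends a given point of type $2$ to a given point of type $2$.
\end{thm}

There is no assumption on the genus, the cusps or the reduction. For example, $X$ can be a Mumford curve and $X'$ a curve with good reduction. In finite terms, there are cofinal towers $(Y_i)$ and $(Y'_i)$ of étale covers of $X$ and $X'$, and morphisms
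\[Y_{1,s}\leftarrow Y'_{1,s}\leftarrow Y_{2,s}\leftarrow Y'_{2,s}\leftarrow\cdots,\]
such that the composite of two consecutive arrows is the reduction of the covering map. The analogous statement for elliptic curves is false, because the projective system remembers the isogeny class of the reduction.

The first step is to extend resolution of non-singularities from modifications to alterations.

\begin{thm}[{th. \ref{alter}, cor. \ref{BT}}]
Let $X$ be a hyperbolic curve over $\overline{\Q}_p$, let $\mcal X$ be a semistable model of $\overline X$ and let $\mcal V\to\mcal X$ be proper and surjective. For every $n$, there is a finite étale cover of $X$ whose stable model $\mcal Y$ dominates $\mcal X$, such that $\mcal Y\to\mcal X$ factors through $\mcal V$ modulo $p^n$.
\end{thm}

In particular, every curve is dominated modulo $p^n$ by an étale cover of $X$. F. Bogomolov and Y. Tschinkel ask in \cite{BT} whether, over $\overline{\Q}$, every curve of genus at least $2$ has an étale cover dominating any given curve. Their question thus has a positive answer modulo every power of $p$.

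To prove this, we start from a ramified cover and modify it above small disks around its branch points, until it becomes étale. The disks are so small that the modification cannot be seen modulo $p^n$. The closest earlier result is the construction in \cite{OAI} of étale covers with a sheet isomorphic to the exterior of given disks. That construction also combines \cite{MT} with covers of degree prime to $p$. Our gluing of covers is the usual rigid patching (cf. \cite{harbater}).

The factorizations so obtained contract curves of positive genus and do not come from morphisms of generic fibers. They do satisfy a numerical condition at the nodes, and we call such morphisms balanced. The second step shows that every balanced morphism onto a semistable reduction is dominated by the reduction of a ramified cover. Together, the two steps show that $\widetilde X_s$ has an extension property which only involves curves over $\overline{\F}_p$. This property characterizes $\widetilde X_s$, by the back-and-forth argument used for projective Fraïssé limits \cite{IS}.

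We do not prove that the perfectoid universal covers are isomorphic, and we do not settle the question of Litt for arbitrary curves. In the last section we settle the latter for a family of Mumford curves.

\begin{thm}[{th. \ref{drinfeld}}]
Let $F$ be a finite extension of $\Q_p$. Let $X_1$ and $X_2$ be quotients of Drinfeld's half-plane by torsion-free cocompact lattices of $\PGL_2(F)$. For every $n$, they have finite étale covers whose stable models are isomorphic modulo $p^n$.
\end{thm}

\section{Berkovich curves and their reductions}

Let $K=\C_p$, let $O$ be its ring of integers and let $k=\overline{\F}_p$ be its residue field. A \emph{proper curve} is a smooth projective connected $K$-curve, which we identify with its Berkovich space. A \emph{nodal curve} is a connected projective $k$-curve with at most ordinary double points, whose irreducible components are smooth. A \emph{branch} of a nodal curve is a closed point of its normalization.

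A \emph{model} of a proper curve is a semistable model $\mcal X$ over $O$ whose special fiber $\mcal X_s$ is a nodal curve in this sense. Stable models keep their usual meaning, the cusps being marked. We write $\mcal X_n=\mcal X\otimes O/p^n$.

\subsection{Models and tubes}
We use the following standard facts (see \cite{BPR} and \cite[\S\S3--5]{ABBR}).
\begin{itemize}
\item A model $\mcal X$ is determined by the finite set $V(\mcal X)$ of points of type $2$ which specialize to generic points. These are its \emph{vertices}. Every finite set of points of type $2$ is contained in such a set, and every formal model is dominated by a model. A finite morphism $f:Y\to X$ extends to $\mcal Y\to\mcal X$ if and only if $f^{-1}(V(\mcal X))\subset V(\mcal Y)$.
\item If $E\subsetneq\mcal X_s$ is closed and connected, its tube $\tube E$ is open and connected. The ends of $\tube E$ correspond to the branches at points of $E$ which lie on components not contained in $E$. We write $B(E)$ for this set of branches. The tube of a closed point is an open disk or an open annulus, and it has a coordinate which is a rational function on $X$.
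\item If $f$ extends to the models, its degree along the end given by a branch $b$ on a non-contracted component is the ramification index of $f_s$ at $b$. Here and below, the ramification index is the valuation of the pullback of a uniformizer, so it includes the inseparable degree.
\end{itemize}
Finite étale covers of $\mcal X_s$ lift to $\mcal X$, and finite analytic covers of a proper curve are algebraic. An étale Galois cover of degree prime to $p$ of an annulus, or of a punctured disk, is a disjoint union of Kummer covers $u^e=t$ (\cite[th. 6.3.5]{berk}).

\subsection{Balanced morphisms}
Let $\phi:Z\to T$ be a non-constant morphism of nodal curves. If $b$ is a branch of a non-contracted component, then $\phi(b)$ is a branch of $T$, and we denote the ramification index by $d_b$. If $E$ is a connected component of a closed fiber of $\phi$, then $B(E)$ is non-empty and consists of such branches.

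\begin{dfn}
The morphism $\phi$ is \emph{balanced} if, for every closed point $t$ of $T$ and every connected component $E$ of $\phi^{-1}(t)$, the integer
\[d_E=\sum_{b\in B(E),\ \phi(b)=c}d_b\]
does not depend on the branch $c$ at $t$.
\end{dfn}

This is a condition at the nodes of $T$ only. It implies that $d_E>0$. The sum of the $d_E$ over the components of $\phi^{-1}(t)$ is the total degree of $\phi$ over any irreducible component through $t$. Hence this degree is the same over all components of $T$, and $\phi$ is surjective.

\begin{lem}\label{balanced}
The reduction of a finite morphism of proper curves is balanced. A composite of balanced morphisms is balanced.
\end{lem}
\begin{proof}
In the first case $\tube E\to\tube t$ is finite and flat, and the sum defining $d_E$ is its degree, computed near the end $c$.

Let $\psi:W\to Z$ and $\phi:Z\to T$ be balanced. Let $E'$ be a connected component of $(\phi\psi)^{-1}(t)$ and let $E$ be the connected component of $\phi^{-1}(t)$ containing $\psi(E')$. For a closed point $z$ of $E$, let $m(z)$ be the sum of the $d_F$, where $F$ runs over the connected components of $\psi^{-1}(z)$ contained in $E'$. If $z$ lies on an irreducible curve $Z_1\subset E$, then $m(z)$ is the total degree of $E'$ over $Z_1$. Therefore $m$ is constant on $E$. The sum of the ramification indices of the elements of $B(E')$ above $c$ is then $md_E$, whatever $c$ is.
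\end{proof}

\section{Resolution of non-singularities for alterations}

\subsection{Definition}
A hyperbolic curve $X$ over $K$ \emph{satisfies resolution of non-singularities} if each of its points of type $2$ is the image of a vertex of the stable model of a finite étale cover (\cite[def. 2.1]{lepage}). This property passes to finite étale covers. It implies that, for every finite set of points of type $2$, there is a Galois cover on which all their preimages are vertices of the stable model. Hence every model of $\overline X$ is dominated by the stable model of a cover.

We use the following theorem as a black box: \emph{every hyperbolic curve over $\overline{\Q}_p$ satisfies resolution of non-singularities} (\cite[th. A]{MT}).

\subsection{Removing ramification inside disks}
We will apply the following gluing twice. Let $\Gamma\to B$ be a finite cover of a proper curve, with $\Gamma$ smooth but possibly disconnected. Let $U\subset B$ be a finite union of disjoint tubes and let $C\subset U$ be compact. For every connected component $\Delta$ of $\Gamma_{|U}$, lying above a connected component $U_\Delta$ of $U$, assume given a smooth finite cover $\Delta'\to U_\Delta$ which, above $U_\Delta\setminus C$, is isomorphic to $N_\Delta\geq1$ copies of $\Delta$.

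Let $N$ be a common multiple of the $N_\Delta$. Glue $N$ copies of $\Gamma_{|B\setminus C}$ to $N/N_\Delta$ copies of each $\Delta'$. One gets a finite cover $\Gamma'\to B$ and a $B$-morphism $\Gamma'_{|B\setminus C}\to\Gamma$, which sends each copy of $\Delta'_{|U\setminus C}$ into $\Delta$. We say that $\Gamma'$ is obtained by \emph{replacing $\Delta$ with $\Delta'$}.

\begin{prop}\label{surgery}
Let $X$ satisfy resolution of non-singularities and let $f:\Gamma\to\overline X$ be a finite morphism of proper curves. Let $D_1,\dots,D_r\subset\overline X$ be disjoint open disks with coordinates $t_j$, each relatively compact in a larger disk. Assume that $f$ is étale outside their centers and that every connected component of $f^{-1}(D_j)$ is a Kummer cover $u^e=t_j$.

Then there are a finite étale cover $Y\to X$, with compactification $\pi:\overline Y\to\overline X$, closed concentric disks $C_j\subset D_j$, and an $\overline X$-morphism
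\[g:\pi^{-1}\Big(\overline X\setminus\bigcup_jC_j\Big)\to\Gamma\]
with the following property. For every connected component $Q$ of $\pi^{-1}(D_j)$, the set $g(Q\setminus\pi^{-1}(C_j))$ lies in a single connected component of $f^{-1}(D_j)$.
\end{prop}

\begin{proof}
Fix a prime $\ell\neq p$.

\emph{Step 1: we reduce to ramification of index $\ell$.} Let $\Delta$ be a component of $f^{-1}(D_j)$, of degree $e$. The polygonal group
\[\langle c_0,\dots,c_4\mid c_0^e=c_1^\ell=\dots=c_4^\ell=c_0\cdots c_4=1\rangle\]
is residually finite, so it has a finite quotient in which the generators have the indicated orders. Hence there is a Galois cover $P\to\P^1$ with index $e$ above $\infty$, with index $\ell$ above four points of $K^*$, and étale elsewhere. Above a small disk around $\infty$, it is a disjoint union of Kummer covers of degree $e$.

Identify $D_j$ with a disk of $\P^1$ by $t_j$, and move $P$ by a homothety of small ratio. Then the four branch points lie in $D_j$, and outside a closed subdisk $P_{|D_j}$ is a disjoint union of copies of $\Delta$. For a general ratio, these four points are not cusps. Replace every $\Delta$ with the corresponding $P_{|D_j}$. One gets a cover $\Gamma_1\to\overline X$ whose ramification indices are $1$ or $\ell$. Its branch points lie in $\bigcup D_j$ and are not cusps.

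\emph{Step 2: we remove this ramification.} Around the branch points of $\Gamma_1$, choose small disjoint open disks $D'\subset\bigcup D_j$ which contain no cusp. Choose them so that $\Gamma_{1|D'}$ is a union of copies of $D'$ and of copies of $u^\ell=t$, where $t$ is a coordinate on $D'$.

By resolution of non-singularities, there is a Galois étale cover $Y_1\to X$ such that, for every $D'$, every connected component $Q$ of the preimage of $D'$ contains a vertex of the stable model. As $Q$ contains no cusp, it is not an open disk. Let $\Gamma_2=\Gamma_1\times_{\overline X}\overline Y_1$. It is smooth because the two branch loci are disjoint, and it is étale over $\overline Y_1$ outside the sets $Q$.

Let $C'\subset D'$ be a closed disk so large that the preimage of $D'\setminus C'$ is a disjoint union of open annuli. Since $Y_1\to X$ is Galois, they all have the same degree $d$ over $D'\setminus C'$. Let $A_1,\dots,A_m$ be those contained in $Q$. A connected component $\Delta$ of $\Gamma_{2|Q}$ is either a copy of $Q$, which we keep, or the $\mu_\ell$-cover $u^\ell=t$. Consider the second case. If $w$ is a coordinate on $A_i$, then $t$ is $w^{\pm d}$ times an $\ell$-th power.

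If $\ell\mid d$, then $\Delta$ is split above every $A_i$. We replace it with $\ell$ copies of $Q$.

If $\ell\nmid d$, then $\Delta_{|A_i}$ is the connected Kummer cover of degree $\ell$. Glue an open disk to $Q$ along each $A_i$. This gives a proper curve $\overline Q$, in which the new disks have centers $o_1,\dots,o_m\notin Q$. As $Q$ is not a disk, either $m\geq2$ or $\overline Q$ has positive genus. So $\overline Q$ has a Galois cover whose group is an $\ell$-group, which has index $\ell$ above every $o_i$ and is étale elsewhere. Indeed, if $m\geq2$, send the inertia generators to the basis vectors of $(\Z/\ell)^m$ modulo the diagonal. If $m=1$, send the two generators of a handle to generators of the Heisenberg group over $\F_\ell$.

Above each new disk, this cover is a union of Kummer covers of degree $\ell$. Hence its restriction $\Delta'$ to $Q$ is étale, and above $\bigcup A_i$ it is a union of copies of $\Delta$. We replace $\Delta$ with $\Delta'$.

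We obtain a finite étale cover $\Gamma_3\to\overline Y_1$. Let $\overline Y$ be one of its connected components. Let $C_j$ contain all the closed disks used in $D_j$, and let $g$ be given by $\Gamma_3\dashrightarrow\Gamma_2\to\Gamma_1\dashrightarrow\Gamma$. The function which sends a point of $\Gamma_{|D_j}$ to its connected component pulls back along these maps. At each replacement it extends to a locally constant function on the whole preimage of $D_j$, since it is constant on each replaced component $\Delta$. This gives the last property.
\end{proof}

\subsection{Sections modulo $p^n$}

\begin{thm}\label{alter}
Let $X$ satisfy resolution of non-singularities. Let $f:\Gamma\to\overline X$ be a finite morphism of proper curves, which extends to models $\mcal G\to\mcal X$, and let $n\geq1$. There are a finite étale cover $Y\to X$, a model $\mcal Y$ of $\overline Y$ above $\mcal X$, and an $\mcal X_n$-morphism $\psi:\mcal Y_n\to\mcal G_n$ such that $\psi_s$ is balanced.
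\end{thm}

\begin{proof}
Let $z_1,\dots,z_r$ be the branch points of $f$. By lemma \ref{balanced} we may refine $\mcal G$. So we assume that every $\gamma\in f^{-1}(z_j)$ specializes to a smooth point. The points congruent to $\gamma$ modulo $p^n$ form a neighborhood of $\gamma$. Choose disks $D_j$ centered at $z_j$ as in proposition \ref{surgery}, so small that the component $\Delta_\gamma$ of $f^{-1}(D_j)$ containing $\gamma$ lies in this neighborhood. Let $Y$, $\pi$, $C_j$ and $g$ be given by the proposition.

Choose $\rho_j\in p^{\Q}$ strictly between the radii of $C_j$ and $D_j$. Set
\[W_j=\{|t_j|\leq\rho_j\}\subset D_j,\qquad W_0=\overline X\setminus\bigcup_j\{|t_j|<\rho_j\}.\]
There is a model $\mcal Y$ above $\mcal X$ such that each $\pi^{-1}(W_j)$ is the generic fiber of a formal open subscheme $\mcal U_j$, and such that $g$ extends to $\mcal U_0$. The $\mcal U_j$ cover $\mcal Y_s$.

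On $\mcal U_0$, let $\psi$ be $g$. For $j\geq1$, the generic fiber of a connected component of $\mcal U_j$ lies in a single component $Q$ of $\pi^{-1}(D_j)$. The map $g$ sends $Q\setminus\pi^{-1}(C_j)$ into a single $\Delta_\gamma$. On this component of $\mcal U_j$, let $\psi$ be the constant morphism $\gamma\in\mcal G(O)$.

Let $a$ be a function on $\mcal G$ defined near the specialization of $\gamma$. On the corresponding part of $\mcal U_0\cap\mcal U_j$, one has $|g^*a-a(\gamma)|\leq|p|^n$ at every point. Since $\mcal Y_s$ is reduced, $g^*a-a(\gamma)$ is divisible by $p^n$. So the two definitions agree modulo $p^n$. Likewise every point of $D_j=f(\Delta_\gamma)$ is congruent to $z_j$ modulo $p^n$, so $\pi$ is the constant morphism $z_j$ on $\mcal U_j$ modulo $p^n$. Thus $\psi$ is an $\mcal X_n$-morphism. In particular $\psi_s$ is not constant.

Let $z$ be a node of $\mcal G_s$. Its tube does not meet any $\Delta_\gamma$. Hence $\psi_s^{-1}(z)$ lies in $\mcal U_0$ and its tube is $g^{-1}(\tube z)$. This tube is finite over $\tube z$, because $g$ is a morphism between finite covers of $\overline X\setminus\bigcup C_j$. As in lemma \ref{balanced}, $\psi_s$ is balanced at $z$.
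\end{proof}

\begin{cor}\label{BT}
Let $X$ satisfy resolution of non-singularities and let $n\geq1$.
\begin{enumerate}[(i)]
\item Let $\mcal X$ be a semistable model of $\overline X$ and let $\mcal V\to\mcal X$ be proper and surjective. Some finite étale cover of $X$ has a stable model $\mcal Y$ above $\mcal X$ with an $\mcal X_n$-morphism $\mcal Y_n\to\mcal V_n$.
\item Let $\mcal X'$ be a semistable model of any proper curve. Some finite étale cover of $X$ has a stable model $\mcal Y$ with a surjective $O$-morphism $\mcal Y_n\to\mcal X'_n$.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), let $\Gamma$ be the normalization of a curve in $\mcal V_K$ which dominates $\overline X$. For (ii), let $\Gamma$ be a common finite cover of the two curves. Choose a model $\mcal G$ of $\Gamma$ which maps to $\mcal V$, or to $\mcal X'$, and which lies above a fine enough model of $\overline X$. Apply theorem \ref{alter}. Then dominate the model it provides by the stable model of a further cover.
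\end{proof}

\section{The reduction of the universal cover}

\subsection{Dominating a balanced morphism}
The aim of this subsection is the following result, which holds for every proper curve.

\begin{prop}\label{realize}
Let $\mcal X$ be a model of a proper curve $X$ and let $\phi:Z\to\mcal X_s$ be balanced. There are a finite morphism of proper curves $\Gamma\to X$, a model $\mcal G$ of $\Gamma$ above $\mcal X$, and a balanced morphism $\psi:\mcal G_s\to Z$ such that $\phi\psi$ is the reduction of $\Gamma\to X$.
\end{prop}

We first treat one component of a fiber. Let $t$ be a closed point of $\mcal X_s$, and let $E$ be a connected component of $\phi^{-1}(t)$ of dimension $1$. It is a nodal curve, and the branches $b\in B(E)$ are attached to it at distinct smooth points $a_b$. Let $\tau$ be a rational function which identifies $\tube t$ with $R=\{|T|<1\}$ or with $R=\{r<|T|<1\}$. Let $R^N$ be the image of $R$ under $T\mapsto T^N$. Its ends correspond to the branches at $t$.

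\begin{lem}\label{local}
There are a proper curve $V$ with a model $\mcal V$, an integer $N\geq1$ and a rational function $h$ on $V$ such that:
\begin{enumerate}[(i)]
\item $\mcal V_s$ is obtained from $E$ by attaching a projective line $L_b$ at each $a_b$;
\item $\tube E=h^{-1}(R^N)$;
\item $h$ maps the end of $\tube E$ given by $L_b$ to the end $\phi(b)$ of $R^N$, with degree $Nd_b$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\epsilon>0$ be rational. Deformations of nodal curves are unobstructed. So $E$ is the special fiber of a model of a proper curve $V$, defined over a finite extension $L$ of $\Q_p$, whose nodes all have thickness $\epsilon$. Lift $a_b$ to $P_b\in V(L)$. We will find $h$ such that the complement of $h^{-1}(R^N)$ is a union of closed disks, one around each $P_b$, strictly inside its residue disk. Adding their boundary points to the vertices then gives $\mcal V$.

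Suppose that $R$ is a disk. For $N$ large, there is $h$ with polar divisor $N\sum d_bP_b$. It is enough to multiply $h$ by a small constant.

Suppose that $R$ is an annulus, and let $\lambda=-\log_pr$. Set $s_b=d_b$ if $\phi(b)$ is the end $|T|\to r$, and $s_b=-d_b$ otherwise. As $\phi$ is balanced, the divisor $\delta=\sum s_bP_b$ has degree $0$. Consider the skeleton of the model together with the rays leading to the $P_b$. On this graph there is a continuous function $H$, affine on edges, with slope $s_b$ towards $P_b$, whose outgoing slopes add up to $0$ at each vertex. It is unique up to a constant, and its oscillation on the skeleton is proportional to $\epsilon$.

For $\epsilon$ small, we can normalize $H$ so that it is rational at the vertices and $0<H<\lambda$ on the skeleton. The set $\Sigma=\{0\leq H\leq\lambda\}$ then cuts each ray at distance less than $\lambda$ from the skeleton.

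Choose $b_0$ with $s_{b_0}<0$, and $m>2g(V)$. Let $J$ be the Jacobian of $V$. The map $\Sym^mV\to J$, $A\mapsto[A-mP_{b_0}]$, is smooth, hence open on $K$-points. Since $J(L)$ is compact, there are arbitrarily large $N$ for which $[N\delta]$ is arbitrarily close to $0$. So we can find $N\geq m$ and a function $h$ with divisor
\[N\delta+mP_{b_0}-A,\]
where $A$ is effective and supported in the disk around $P_{b_0}$ at distance $\lambda$ from the skeleton.

By the slope formula \cite[\S5]{BPR}, after multiplying $h$ by a constant, $-\log_p|h|=NH$ on $\Sigma$. Moreover $|h|$ is constant on the disks attached to $\{0<H<\lambda\}$. The closed disk cut off around $P_b$ contains no pole of $h$ if $s_b>0$, and no zero if $s_b<0$. By the maximum principle, $|h|\leq r^N$ on it in the first case, and $|h|\geq1$ in the second. This gives (ii), and (iii) is read from the slopes.
\end{proof}

\begin{proof}[Proof of proposition \ref{realize}]
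Write $T=\mcal X_s$ and let $d$ be the degree of $\phi$. Let $S\subset T$ consist of the nodes of $T$ and the images of the nodes of $Z$. It contains the images of the contracted components. If a connected component of $\phi^{-1}(S)$ is a point, insert a projective line in $Z$ at this point. The contraction of this line is balanced. So we may assume that every connected component $E$ of $\phi^{-1}(S)$ has dimension $1$. Let $V_E$, $\mcal V_E$, $h_E$, $N_E$ be given by lemma \ref{local}, for the coordinate $\tau_t$ at $t=\phi(E)$.

\emph{Step 1: a Galois cover which maps to each piece of $Z$.} Choose a finite Galois cover $\pi:\Gamma_0\to X$, with group $G$, such that:
\begin{enumerate}[(a)]
\item for every $E$, there is a finite morphism $q_E:\Gamma_0\to V_E$ with $h_E\circ q_E=(\tau_t\circ\pi)^{N_E}$;
\item whenever a component $Z_1$ of $Z$ dominates a component $T_1$ of $T$, the extension $k(Z_1)/k(T_1)$ embeds in the residue field of each point of $\Gamma_0$ above the vertex $T_1$.
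\end{enumerate}
Both conditions hold as soon as $K(\Gamma_0)$ contains finitely many given finite extensions of $K(X)$. For (b), adjoin successively roots of monic lifts of minimal polynomials.

Choose a $G$-invariant model $\mcal G_0$ of $\Gamma_0$ above $\mcal X$ and above every $\mcal V_E$. Subdividing the edges of its skeleton, we may assume that the components $M$ of $\mcal G_{0,s}$ which are not contracted in $T$ are disjoint. Then $\mcal G_{0,s}$ is the union of these curves $M$ and of the one-dimensional connected components $F$ of the fibers of $\pi_s$. We call them the \emph{pieces}. Two pieces can only meet at a node joining some $M$ to some $F$. We call such a node a \emph{junction}, and identify it with the corresponding branch $y\in B(F)$ of $M$. The $M$'s contain no other nodes.

The group $G$ is transitive on the non-contracted branches above a given branch $c$ of $T$. So they all have the same ramification index $e_c$. Also, the stabilizer $G_M$, or $G_F$, is transitive on those which lie on $M$, or in $B(F)$.

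By (b), if $M$ and $Z_1$ dominate the same component of $T$, there is a $T$-morphism $\mu:M\to Z_1$. If $\mu(y)=b$ and $\phi(b)=c$, the ramification index of $\mu$ at $y$ is $e_c/d_b$. Hence $b$ has $d_b\deg(\mu)/e_c$ preimages. So, among the branches of $M$ above $c$,
\begin{equation}\label{propM}
\text{the proportion sent to $b$ is }d_b/\deg(Z_1/T_1).
\end{equation}

Now let $t\in S$. Let $F$ and $E$ be connected components of $\pi_s^{-1}(t)$ and $\phi^{-1}(t)$. The tube $\tube t$ is a connected component of $\tau_t^{-1}(R)$. By (a) and lemma \ref{local}, $\tube F$ is therefore a connected component of $q_E^{-1}(\tube E)$. So $F$ is a connected component of $q_{E,s}^{-1}(E)$ and maps onto $E$. In particular it is a piece.

The component carrying $y\in B(F)$ is not mapped into $E$, so it maps onto a line $L_b$. We then say that $y$ is sent to $b$. By lemma \ref{local}(iii), $y$ and $b$ lie above the same branch $c$, and the ramification index of $q_{E,s}$ at $y$ is again $e_c/d_b$. Compute the degree of $\tube F\to\tube E$ near the end $b$. One finds that, among the elements of $B(F)$ above $c$,
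\begin{equation}\label{propF}
\text{the proportion sent to $b$ is }d_b/d_E.
\end{equation}
If a piece $F$ lies above $t\notin S$, each connected component $E$ of $\phi^{-1}(t)$ is a smooth point, with a single branch $b$. We then use the constant map $F\to E$ and send every $y\in B(F)$ to $b$. So \eqref{propF} holds in this case too.

\emph{Step 2: matching.} We define on each piece a random $T$-morphism to $Z$.
\begin{itemize}
\item On $M$, choose $Z_1$ with probability $\deg(Z_1/T_1)/d$. Precompose $\mu$ with a uniformly chosen element of $G_M$.
\item On $F$, choose $E$ with probability $d_E/d$. Precompose the map $F\to E$, together with its effect on $B(F)$, with a uniformly chosen element of $G_F$.
\end{itemize}
Let $y$ be a junction above $c$, and let $b$ be a non-contracted branch of $Z$ above $c$. By transitivity, \eqref{propM} and \eqref{propF}, the probability that $y$ is sent to $b$ is $d_b/d$ on both sides of the junction.

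All these probabilities are rational. So, for some $m$, each distribution is the uniform distribution on a list of $m$ morphisms. Take $m$ copies of each piece, labelled by its list. At each junction $y$, there is a bijection between the copies of the two adjacent pieces which preserves the branch to which $y$ is sent. Glue the copies along these bijections. The result is a finite étale cover of $\mcal G_{0,s}$, on which the labels glue to a $T$-morphism to $Z$. Take a connected component and lift it to a finite étale cover $\mcal G\to\mcal G_0$. Its generic fiber is $\Gamma$, and we have a $T$-morphism $\psi:\mcal G_s\to Z$.

It remains to see that $\psi$ is balanced. A node $z$ of $Z$ lies on some $E$, and so defines a node of $\mcal V_{E,s}$, the branch $b$ corresponding to the branch of $L_b$. Each connected component of $\psi^{-1}(z)$ lies in a copy of a piece $F$, labelled by $q_E\gamma$ for some $\gamma\in G_F$. It is identified with a connected component of $(q_E\gamma)_s^{-1}(z)$.

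The two maps have the same ramification indices at the adjacent branches. This is clear for branches inside $F$, and at a junction both indices are $e_c/d_b$. Since $(q_E\gamma)_s$ is balanced by lemma \ref{balanced}, so is $\psi$.
\end{proof}

\subsection{The extension property}

\begin{dfn}
A \emph{tower} is a sequence $T_0\leftarrow T_1\leftarrow\cdots$ of nodal curves and balanced morphisms. It has the \emph{extension property} if, for every $i$ and every balanced $\phi:Z\to T_i$, there are $j>i$ and a balanced $\psi:T_j\to Z$ such that $\phi\psi$ is the transition map.
\end{dfn}

\begin{lem}\label{fraisse}
Two towers with the extension property are isomorphic as pro-schemes over $k$.
\end{lem}
\begin{proof}
Let $(T_i)$ and $(T'_i)$ be the towers. Lift $T_0$ and $T'_0$ to proper curves, and reduce a common finite cover. This gives a nodal curve $Z$ with balanced morphisms to $T_0$ and $T'_0$.

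The extension property gives a balanced morphism $T_{i_1}\to Z\to T'_0$. Applying it to this morphism, one gets $T'_{j_1}\to T_{i_1}$ above $T'_0$. One then gets $T_{i_2}\to T'_{j_1}$ above $T_{i_1}$, and so on. The indices increase strictly, and any two consecutive arrows compose to a transition map. So these arrows define inverse isomorphisms of pro-schemes.
\end{proof}

Let $X$ satisfy resolution of non-singularities. Consider the pairs $(Y,\mcal Y)$, where $Y$ is a pointed connected finite étale cover of $X$ and $\mcal Y$ is a model of $\overline Y$. They form a cofiltered system. This system and that of the stable models are cofinal in one another.

There are countably many covers. So there is a cofinal sequence $(Y_i,\mcal Y_i)$, with $Y_i$ Galois over $X$ and $\mcal Y_i$ invariant under $\Gal(Y_i/X)$. By lemma \ref{balanced}, the $T_i=\mcal Y_{i,s}$ form a tower, which represents $\widetilde X_s$.

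\begin{prop}\label{extension}
The tower $(T_i)$ has the extension property.
\end{prop}
\begin{proof}
Let $\phi:Z\to T_i$ be balanced. Proposition \ref{realize} gives a finite cover of $\overline Y_i$, a model $\mcal G$ and a balanced $T_i$-morphism $\mcal G_s\to Z$. Theorem \ref{alter}, applied to $Y_i$, gives a pair $(Y,\mcal Y)$ above $(Y_i,\mcal Y_i)$ and a balanced $T_i$-morphism $\mcal Y_s\to\mcal G_s$. Some $(Y_j,\mcal Y_j)$ with $j>i$ dominates $(Y,\mcal Y)$. The composite $T_j\to\mcal Y_s\to\mcal G_s\to Z$ is balanced by lemma \ref{balanced}.
\end{proof}

\subsection{Uniformization}
The space $|\widetilde X|$ can be recovered from $\widetilde X_s$. For fixed $Y$, the limit of the spaces $\mcal Y_s$ over all models is the underlying space of the adic curve $\overline Y$. It maps continuously onto $\overline Y{}^{\,\mathrm{an}}$, and each fiber is the closure of a point of rank one (\cite{vdPS}).

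Passing to the limit over $Y$, one gets a continuous surjection $\varprojlim T_i\to|\widetilde X|$ from a quasi-compact space to a Hausdorff space. Each of its fibers is the closure of a point. Hence $|\widetilde X|$ is the largest Hausdorff quotient of $\varprojlim T_i$.

A point of $|\widetilde X|$ is \emph{of type $2$} if its image in $\overline X$ is. Such a point is given by irreducible components $M_i\subset T_i$, for $i$ large, with $M_{i+1}$ mapping onto $M_i$.

\begin{thm}\label{unif}
Let $X$ and $X'$ be hyperbolic curves over $\C_p$ which satisfy resolution of non-singularities, for instance any two hyperbolic curves over $\overline{\Q}_p$. Let $x\in|\widetilde X|$ and $x'\in|\widetilde X'|$ be of type $2$. There is an isomorphism of pro-schemes $\widetilde X_s\simeq\widetilde X'_s$ over $\overline{\F}_p$, such that the induced homeomorphism $|\widetilde X|\simeq|\widetilde X'|$ sends $x$ to $x'$.
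\end{thm}
\begin{proof}
The existence of an isomorphism follows from proposition \ref{extension} and lemma \ref{fraisse}. It induces a homeomorphism by the discussion above.

Dropping the first terms of the towers, we may assume that $x$ and $x'$ are given by components $M_i\subset T_i$ and $M'_i\subset T'_i$ for all $i\geq0$. We run the proof of lemma \ref{fraisse} in such a way that every arrow sends the marked component onto the marked component.

To start, choose rational functions on $\overline Y_0$ and $\overline Y{}'_0$ with non-constant reductions on $M_0$ and $M'_0$. They send the corresponding vertices to the Gauss point of $\P^1$. So some component of the normalization of $\overline Y_0\times_{\P^1}\overline Y{}'_0$ has a point above both vertices. Its reduction gives $Z$, with a marked component which dominates $M_0$ and $M'_0$.

Next, let $\phi:Z\to T_i$ be balanced and let $M\subset Z$ be a component which dominates $M_i$. Let $\psi:T_j\to Z$ be given by the extension property. Since $\psi$ is surjective, some component $M^*$ of $T_j$ maps onto $M$. Both $M^*$ and $M_j$ dominate $M_i$, so $M^*=\gamma M_j$ for some $\gamma\in\Gal(Y_j/Y_i)$. Then $\psi\gamma$ is also a balanced $T_i$-morphism, and it maps $M_j$ onto $M$.
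\end{proof}

\begin{rem}
There is thus a single compact space $\mathbf H$ such that the Berkovich space of every proper hyperbolic curve over $\overline{\Q}_p$ is the quotient of $\mathbf H$ by its fundamental group, compatibly with all finite étale covers. Covers of degree divisible by $p$ are essential. The Galois covers of degree prime to $p$ of a curve with good reduction all have good reduction, so their reductions are irreducible, unlike those of a Mumford curve.
\end{rem}

\section{Quotients of Drinfeld's half-plane}

Let $F$ be a finite extension of $\Q_p$, with uniformizer $\varpi$. Let $G=\PGL_2(F)$ and let $\mathbb T$ be its Bruhat--Tits tree. Let $\widehat\Omega$ be the standard formal model of Drinfeld's half-plane, whose irreducible components are indexed by the vertices of $\mathbb T$.

A torsion-free cocompact lattice $\Lambda\subset G$ acts freely on the vertices and on the unoriented edges of $\mathbb T$. The quotient $\widehat\Omega/\Lambda$ is the stable model of a Mumford curve of genus at least $2$, and subgroups of finite index give finite étale covers. Such lattices can be deformed, so two of these curves have in general no common finite étale cover.

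\begin{thm}\label{drinfeld}
Let $\Lambda_1,\Lambda_2\subset G$ be torsion-free cocompact lattices and let $n\geq1$. There are subgroups of finite index $\Lambda'_i\subset\Lambda_i$ such that $\widehat\Omega/\Lambda'_1$ and $\widehat\Omega/\Lambda'_2$ are isomorphic modulo $\varpi^n$.
\end{thm}

The first half of the proof is a case of the symmetry-restricted form of Leighton's theorem, due to S. Shepherd and to G. Gardam and D. Woodhouse \cite{shepherd}. We include the short argument.

\begin{proof}
Let $N(v,r)$ be the ball of radius $r$ around a vertex $v$, and let $r=n+3$. If $e$ is the edge joining $v$ and $w$, let $N(e)=N(v,r)\cap N(w,r)$.

Let $\mathbb V$ be the set of pairs $(v,\alpha)$, where $\alpha$ is the restriction to $N(v,r)$ of an element of $G$. Let $\mathbb E$ be the set of pairs $(e,\alpha)$, where $\alpha$ is the restriction to $N(e)$ of an element of $G$. The group $\Lambda_1\times\Lambda_2$ acts on both sets, by $(v,\alpha)\mapsto(\lambda_1v,\lambda_2\alpha\lambda_1^{-1})$ and the same formula for edges. These actions are free and have finitely many orbits.

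Some element of $G$ exchanges the two ends $v,w$ of $e$. So the pointwise stabilizers of $N(v,r)$ and $N(w,r)$ have the same index in that of $N(e)$. Therefore each $(e,\alpha)$ has as many extensions to $N(v,r)$ as to $N(w,r)$. Choose bijections between these sets of extensions, equivariantly under $\Lambda_1\times\Lambda_2$. They define the edges of a graph with vertex set $\mathbb V$.

Both $(v,\alpha)\mapsto v$ and $(v,\alpha)\mapsto\alpha(v)$ are coverings of $\mathbb T$. Hence they restrict to isomorphisms on a connected component $\mathbb T'$. The stabilizer $\Lambda$ of $\mathbb T'$ acts freely and cocompactly on it. So $\Lambda$ projects isomorphically onto subgroups of finite index $\Lambda'_i\subset\Lambda_i$.

For every $v$, choose $g_v\in G$ representing the vertex of $\mathbb T'$ above $v$. Then:
\begin{itemize}
\item $v\mapsto g_v(v)$ is an automorphism of $\mathbb T$;
\item if $v$ and $w$ are at distance at most $2$, then $g_v$ and $g_w$ agree on $N(v,n+1)$;
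\item if $(\lambda_1,\lambda_2)\in\Lambda$, then $g_{\lambda_1v}\lambda_1$ and $\lambda_2g_v$ agree on $N(v,n+1)$.
\end{itemize}

Let $U_v\subset\widehat\Omega$ be the complement of the components at distance at least $2$ from $v$. These open subschemes cover $\widehat\Omega$, and $U_v$ meets $U_w$ only if $v$ and $w$ are at distance at most $2$.

An element of $G$ which fixes $N(v,n+1)$ pointwise acts trivially on $U_v$ modulo $\varpi^n$. Indeed, $U_v$ embeds in the product of the projective lines $\P^1_{O_F}$ attached to the vertices $w\in N(v,1)$. The element fixes $N(w,n)$, hence all points of the corresponding $\P^1(O_F/\varpi^n)$. So it is the identity on this line modulo $\varpi^n$.

Therefore the isomorphisms $g_v:U_v\to U_{g_v(v)}$ glue modulo $\varpi^n$ to an automorphism of $\widehat\Omega/\varpi^n$. It carries the action of $\Lambda'_1$ to that of $\Lambda'_2$, and we conclude by taking quotients.
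\end{proof}

\begin{thebibliography}{99}

\bibitem{ABBR} O. Amini, M. Baker, E. Brugallé and J. Rabinoff, \emph{Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta}, Res. Math. Sci. \textbf{2} (2015).

\bibitem{BPR} M. Baker, S. Payne and J. Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. \textbf{605} (2013), 93--121.

\bibitem{berk} V. Berkovich, \emph{Étale cohomology for non-Archimedean analytic spaces}, Publ. Math. IHÉS \textbf{78} (1993), 5--161.

\bibitem{BT} F. Bogomolov and Y. Tschinkel, \emph{Unramified correspondences}, arXiv:math/0202223.

\bibitem{harbater} D. Harbater, \emph{Patching and Galois theory}, Galois groups and fundamental groups, MSRI Publ. \textbf{41} (2003), 313--424.

\bibitem{heuer} B. Heuer, \emph{Pro-étale uniformisation of abelian varieties}, arXiv:2105.12604.

\bibitem{IS} T. Irwin and S. Solecki, \emph{Projective Fraïssé limits and the pseudo-arc}, Trans. Amer. Math. Soc. \textbf{358} (2006), 3077--3096.

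\bibitem{KM} J. Kahn and V. Markovic, \emph{The good pants homology and the Ehrenpreis conjecture}, Ann. of Math. \textbf{182} (2015), 1--72.

\bibitem{lepage} E. Lepage, \emph{Resolution of nonsingularities for Mumford curves}, Publ. RIMS \textbf{49} (2013), 861--891.

\bibitem{MT} S. Mochizuki and S. Tsujimura, \emph{Resolution of nonsingularities, point-theoreticity, and metric-admissibility for $p$-adic hyperbolic curves}, RIMS preprint, version of March 2024.

\bibitem{OAI} OpenAI, \emph{Étale covers with a prescribed exterior sheet}, preprint, September 2026, github.com/openai/math.

\bibitem{vdPS} M. van der Put and P. Schneider, \emph{Points and topologies in rigid geometry}, Math. Ann. \textbf{302} (1995), 81--103.

\bibitem{shepherd} S. Shepherd, \emph{Two generalisations of Leighton's theorem}, with an appendix by G. Gardam and D. Woodhouse, Groups Geom. Dyn. \textbf{16} (2022), 743--778.

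\bibitem{tamagawa} A. Tamagawa, \emph{Resolution of nonsingularities of families of curves}, Publ. RIMS \textbf{40} (2004), 1291--1336.

\end{thebibliography}

\end{document}
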